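\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\G}{\Gamma}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\bs}{\backslash}

\begin{document}

\title[Uniform lattices for Kac--Moody Fuchsian buildings]{On the existence and commensurability of uniform lattices for Kac--Moody Fuchsian buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a uniform lattice in every complete Kac--Moody group over a finite field whose building is Fuchsian with non-triangular chambers. We show that, up to commensurability, it is the only uniform lattice in the full automorphism group of the building. Over large fields the construction also applies to every Weyl group with triangle-free nerve. We use the nonuniform lattice of an auxiliary Kac--Moody group to solve a system of gluing equations. It follows that any two finitely generated groups quasi-isometric to one of these Fuchsian buildings have isomorphic subgroups of finite index.
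\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Let $A=(a_{st})_{s,t\in S}$ be a generalised Cartan matrix, and let $\Lambda$ be the minimal, split, simply connected Kac--Moody group of type $A$ over $\F_q$. Its Weyl group $W$ has Coxeter numbers $m_{st}=2,3,4,6,\infty$ according as $a_{st}a_{ts}=0,1,2,3$ or $a_{st}a_{ts}\geq 4$. The group $\Lambda$ acts on a locally finite building $X$ of type $W$, and the closure $G$ of its image in $\Aut(X)$ is the \emph{complete Kac--Moody group}. A subgroup of $G$ or of $\Aut(X)$ is a \emph{uniform lattice} if it acts properly and cocompactly on $X$. Two lattices are \emph{commensurable} if, after conjugating one of them in $\Aut(X)$, their intersection has finite index in both. The building is \emph{Fuchsian} if $W$ is generated by the reflections in the sides of a compact hyperbolic $k$--gon. It is then a complex of $k$--gons, and its links are rank $2$ buildings of finite Chevalley groups.

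For $q$ large, $G$ has a nonuniform lattice (Carbone--Garland,~\cite{cg}; R\'emy,~\cite{r1}). Uniform lattices in $G$ have been harder to find. Examples with $W$ right-angled are due to R\'emy--Ronan~\cite{rr} and Capdeboscq--Thomas~\cite{ct}, and the latter also treated free products of finite Weyl groups. Some groups fixed by involutions are uniform lattices as well (Gramlich--Horn--M\"uhlherr,~\cite{ghm}). On the other hand there are none if $A$ has an affine subdiagram of type other than $\tilde A_n$ (see~\cite{ct}). Bourdon~\cite{b}, Gaboriau--Paulin~\cite{gp} and Vdovina~\cite{v} constructed particular Fuchsian buildings together with uniform lattices, and Thomas~\cite{t1} found infinite families of lattices for certain buildings with $k$ divisible by $4$. Whether a given hyperbolic building has a lattice, and which of its lattices are commensurable, are basic problems of the subject~\cite{fht,t2}. Commensurability theorems were proved by Haglund~\cite{h} for Bourdon's buildings and some Davis complexes, and by Shepherd~\cite{s} for right-angled buildings.

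We solve both problems, for uniform lattices, on all Kac--Moody Fuchsian buildings whose chambers are not triangles.

\begin{theorem}\label{t:fuchsian}
Suppose that $X$ is Fuchsian and that its chambers have $k\geq 4$ sides. Then, for every $q$:
\begin{enumerate}
\item $\Lambda$ has a torsion-free subgroup $\G$ which is a uniform lattice in $G$;
\item every uniform lattice in $\Aut(X)$ is commensurable to $\G$; and
\item every finitely generated group quasi-isometric to $X$ has a finite index subgroup isomorphic to a finite index subgroup of $\G$.
\end{enumerate}
\end{theorem}

There is no condition on the parity of $k$ or on the angles, and the links need not be isomorphic to each other. By (2), every uniform lattice in $\Aut(X)$ is virtually conjugate into $\Lambda$.

The existence statement extends beyond polygons. The \emph{nerve} of $W$ is the graph on $S$ in which $s\neq t$ are adjacent when $m_{st}<\infty$, and $\lk(s)$ is the set of neighbours of $s$. The group $W$ has \emph{type FC} if every clique of the nerve generates a finite group. Let $A^\circ$ be obtained from $A$ by setting $a_{st}=0$ whenever $m_{st}=\infty$, and let $W^\circ$ be its Weyl group.

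\begin{theorem}\label{t:general}
Suppose that $W$ has type FC, that each $\lk(s)$ generates a finite subgroup of $W^\circ$, and that $\sum_{w\in W^\circ}q^{-\ell(w)}<\infty$. Then $\Lambda$ has a torsion-free subgroup which is a uniform lattice in $G$. In particular, this holds whenever the nerve has no triangles and $q\geq |S|$.
\end{theorem}

Theorem~\ref{t:general} also applies in higher dimensions. For example, take a hyperbolic dodecahedron with dihedral angles $\pi/2$ and $\pi/3$, in which the five edges leaving any face do not all have angle $\pi/3$, and let $q\geq 12$. We do not settle the case of triangular chambers, nor that of arbitrary type FC.

The construction has three steps. A finite chamber system carrying the labelling of Ronan--Tits~\cite{rt} gives a uniform lattice inside $\Lambda$. The nonuniform lattice of type $A^\circ$ gives a labelled chamber system which is infinite but has finite measure. We then cut this system into pieces and reassemble them into a finite one. The use of colourings and of a measure to solve gluing equations is adapted from Agol~\cite{a}, and the pieces are matched using a form of the canonical completion of Haglund--Wise~\cite{hw}. For commensurability we also use Haglund's idea of killing holonomy by separability~\cite{h}, and Woodhouse's use of Haar measure in Leighton's theorem~\cite{w}.

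\section{Preliminaries}\label{s:preliminaries}

A \emph{chamber system} over $I\subset S$ is a set $Y$ with an equivalence relation $\sim_s$ for each $s\in I$, whose classes are the \emph{$s$--panels}. For $J\subset I$, the \emph{$J$--residues} are the classes of the relation generated by the $\sim_s$ with $s\in J$. A set $T\subset S$ is \emph{spherical} if it generates a finite subgroup $W_T$, and a $T$--residue is then called a \emph{cell of type $T$}. Chambers and panels are cells. Maps of chamber systems preserve types. A map is a \emph{covering over $J$} if it takes each cell of type $T\subset J$ isomorphically onto a cell.

A covering over $S$ induces a topological covering of the realisations of the posets of cells. For the building $X$ this realisation is CAT(0), and residues are convex in it~\cite{d}. Hence a connected chamber system which covers $X$ is isomorphic to $X$. Also, a group acting freely on the cells of $X$ with finitely many orbits is a torsion-free uniform lattice.

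In a building, a $J$--residue and a $J'$--residue which meet do so in a $(J\cap J')$--residue. Three residues $R_1,R_2,R_3$ which meet pairwise have a common chamber, namely the projection to $R_3$ of any chamber of $R_1\cap R_2$.

We next recall the structure of $\Lambda$ (see~\cite{ti2}, \cite{r2} and Chapter~8 of~\cite{ab}). It has root groups $U_\alpha$, isomorphisms $x_s\colon\F_q\to U_{\alpha_s}$, and subgroups $U_\pm\leq B_\pm$. The chambers of $X$ are the cosets in $\Lambda/B_+$, and those of the twin building $X_-$ are the cosets in $\Lambda/B_-$. The standard lifts $n_s$ of the generators of $W$ satisfy the braid relations, so define elements $n_w$. We use the Bruhat and Birkhoff decompositions in the following form.
\begin{enumerate}
\item[(K1)] Let $w=s_1\cdots s_l$ be reduced and $\beta_i=s_1\cdots s_{i-1}\alpha_{s_i}$. Multiplication is a bijection from $U_{\beta_1}\times\cdots\times U_{\beta_l}$ to $U_+\cap n_wU_-n_w^{-1}$, and this group acts simply transitively on $B_+n_wB_+/B_+$.
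\item[(K2)] Put $U^w=U_-\cap n_wU_-n_w^{-1}$. Each chamber of $X$ equals $un_wB_+$ for a unique $w\in W$ and a unique $u\in U^w$.
\item[(K3)] The group $U_-$ acts faithfully on $X_-$. The stabiliser of $n_wB_-$ is $U^w$, which has index $q^{\ell(w)}$. If $\ell(ws)<\ell(w)$, then $U^{ws}$ is the disjoint union of the cosets $U^w n_wx_s(a)n_w^{-1}$, for $a\in\F_q$.
\end{enumerate}

Let $\PP=\F_q\cup\{\infty\}$. Put $e_s(a)=x_s(a)n_s^{-1}$ for $a\in\F_q$, and $e_s(\infty)=1$. For $w=s_1\cdots s_l$ reduced, let
\[
F_w=\{e_{s_1}(a_1)\cdots e_{s_l}(a_l) : a_i\in\F_q\}.
\]
By (K1) we have $F_w=(U_+\cap n_wU_-n_w^{-1})\,n_{w^{-1}}^{-1}$, so $F_w$ does not depend on the reduced word. For $T$ spherical, let $\Delta_T$ be the union of the $F_w$ with $w\in W_T$. The map $g\mapsto gB_+$ identifies $\Delta_T$ with the cell of type $T$ containing $B_+$. Its $s$--panels are the sets $\{ge_s(a):a\in\PP\}$, where $g\in F_w$ and $\ell(ws)>\ell(w)$. We give the chamber $ge_s(a)$ of this panel the \emph{$s$--label} $a$. These products are computed in the finite Chevalley group with Cartan matrix $(a_{st})_{s,t\in T}$, so $\Delta_T$ and its labels depend only on that matrix and on $q$.

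A \emph{labelling} of a chamber system over $I$ is a family of functions $\lambda_s$ with values in $\PP$, for $s\in I$, such that $\lambda_s$ is bijective on each $s$--panel. An \emph{$A$--system} is a labelled chamber system in which every cell of type $T$ is isomorphic to $\Delta_T$, with its labels.

\begin{proposition}\label{p:lattice}
Let $Y$ be a finite connected $A$--system over $S$. Then there is a subgroup $\G\leq\Lambda$, acting freely on the cells of $X$, with $\G\bs X\cong Y$.
\end{proposition}

\begin{proof}
Make $Y\times\Lambda$ a chamber system by declaring that $(c,g)\sim_s(d,h)$ when
\[
c\sim_s d \quad\text{and}\quad g\,e_s(\lambda_s(c))^{-1}=h\,e_s(\lambda_s(d))^{-1}.
\]
Let $R$ be a cell of $Y$ of type $T$, with labelled isomorphism $\phi\colon R\to\Delta_T$. If $c\sim_s d$ in $R$, with $s\in T$, then $\phi(c)^{-1}\phi(d)=e_s(\lambda_s(c))^{-1}e_s(\lambda_s(d))$. So the cells of type $T$ lying over $R$ are the sets $\{(c,g\phi(c)):c\in R\}$, for $g\in\Lambda$. It follows that $(c,g)\mapsto c$ and $(c,g)\mapsto gB_+$ are both coverings. The second therefore identifies any component $\widetilde Y$ of $Y\times\Lambda$ with $X$.

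The group $\Lambda$ acts by left multiplication on the second factor. Let $\G$ be the stabiliser of $\widetilde Y$. It acts simply transitively on each fibre of $\widetilde Y\to Y$. Since cells inject into $Y$, it acts freely on cells.
\end{proof}

Finally, a \emph{measured system} is a chamber system $\Omega$, with cells of bounded size, which is also a standard probability space, such that each $\sim_s$ is a measure-preserving Borel equivalence relation. The relations generated by several $\sim_s$ then preserve the measure too. In particular, if the $J$--residues are finite, a random chamber is uniformly distributed in its $J$--residue. Labellings of $\Omega$ are required to be Borel. A \emph{decoration} is a Borel function on $\Omega$ with finitely many values. We will use the theorem of Kechris--Solecki--Todorcevic~\cite{kst} that a Borel graph of bounded degree has a proper Borel colouring with finitely many colours.

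\section{Construction of lattices}\label{s:construction}

We begin with a measured version of the nonuniform lattice of~\cite{cg,r1}. It will be applied to $A^\circ$ and its principal submatrices.

\begin{lemma}\label{l:birkhoff}
For any generalised Cartan matrix $A$ with $\sum_{w\in W}q^{-\ell(w)}<\infty$, there is a measured $A$--system all of whose components are isomorphic to $X$.
\end{lemma}

\begin{proof}
Let $\widehat U$ be the closure of $U_-$ in $\Aut(X_-)$, a compact group, and let $\widehat U^w$ be the stabiliser in $\widehat U$ of $n_wB_-$. Form the set of symbols $[u,g]$, with $u\in\widehat U$ and $g\in\Lambda$, subject to $[uv,g]=[u,vg]$ for $v\in U_-$. The group $\Lambda$ acts freely on this set from the right. Put
\[
\Omega_w=\{[u,n_w]:u\in\widehat U^w\},\qquad \Omega=\bigcup_{w\in W}\Omega_w .
\]
By (K2) the $\Omega_w$ are disjoint copies of the $\widehat U^w$. Haar measure on $\widehat U$ gives $\Omega_w$ mass $q^{-\ell(w)}$, and we normalise the total mass to be $1$.

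If $\ell(ws)<\ell(w)$ and $a\in\F_q$, then
\[
[u,n_w]\,e_s(a)=[u\,n_wx_s(a)n_w^{-1},\,n_{ws}].
\]
So by (K3) the $q$ maps $z\mapsto ze_s(a)$ preserve the measure, and take $\Omega_w$ to sets which partition $\Omega_{ws}$. We define the $s$--panels to be the sets $\{ze_s(a):a\in\PP\}$, for $z\in\Omega_w$ with $\ell(ws)<\ell(w)$, and give $ze_s(a)$ the $s$--label $a$.

Let $T$ be spherical. Passing from a chamber of $\Omega_w$ with finite $s$--label to the chamber labelled $\infty$ in its $s$--panel replaces $w$ by the longer element $ws$. Hence every cell of type $T$ contains some $z\in\Omega_w$ with $w$ longest in $wW_T$. That cell is then $z\Delta_T$, with the labels of $\Delta_T$. Thus $\Omega$ is a measured $A$--system.

Now fix $u\in\widehat U$. By density, there are $v_w\in U_-$ with $uv_w\in\widehat U^w$. Then $[u,g]\in\Omega_w$ if and only if $g\in v_wU^wn_w$. By (K2), the map $[u,g]\mapsto gB_+$ is a bijection from the intersection of $\Omega$ with the orbit $[u,1]\Lambda$ onto $X$. It takes panels onto panels, so is an isomorphism.
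\end{proof}

The next two lemmas produce finite systems. Call $I=\{s_0,\ldots,s_n\}\subset S$ a \emph{path} if its only adjacent pairs in the nerve are the \emph{edges} $T_i=\{s_{i-1},s_i\}$.

\begin{lemma}\label{l:path}
Let $I$ be a path. For each edge $T_i$ let $\Omega_i$ be a measured system over $T_i$, with a decoration taking values in a fixed finite set $D$. Suppose that $\Omega_i$ and $\Omega_{i+1}$ give the same distribution on isomorphism classes of decorated $s_i$--panels. Let $p$ be a function on $D$ which takes each value with rational probability. Then there is a nonempty finite decorated chamber system $Y$ over $I$, such that each cell of type $T_i$ is isomorphic to a decorated cell of $\Omega_i$, and $p$ has the same distribution on $Y$ as on the $\Omega_i$.
\end{lemma}

\begin{proof}
Take an unknown $n_\tau$ for each $i$ and each isomorphism class $\tau$ of decorated cells of type $T_i$ in $\Omega_i$. Let $Y_i$ consist of $n_\tau$ copies of each $\tau$. We require that $Y_i$ and $Y_{i+1}$ have equally many decorated $s_i$--panels of each class, and that $p$ have the given distribution. These are homogeneous linear equations with rational coefficients. They are solved by taking $n_\tau$ to be the measure of the union of the cells of class $\tau$, divided by $|\tau|$. Hence they have a nonzero solution in nonnegative integers. Identify each $Y_i$ with $Y_{i+1}$ by a bijection preserving decorations and $s_i$--panels, to obtain $Y$.
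\end{proof}

Let $V$ be a chamber system over $K\subset S$. A \emph{colouring} of $V$ is a family of finite-valued functions $\kappa_s$, for $s\in K$, such that:
\begin{enumerate}
\item[(C1)] $\kappa_s$ is constant on $t$--panels, for all $t\in K\cap\lk(s)$;
\item[(C2)] if $s\in T$, two chambers in a cell of type $T$ with the same value of $\kappa_s$ lie in a common cell of type $T-\{s\}$; and
\item[(C3)] if $s\neq t$ are in $T$, the chambers $c,d$ lie in a cell $R$ of type $T$, and $(\kappa_s,\kappa_t)$ takes the value $(\kappa_s(c),\kappa_t(d))$ somewhere on $V$, then it takes this value on $R$.
\end{enumerate}
If no two elements of $K$ are adjacent, this says only that $\kappa_s$ is injective on $s$--panels.

\begin{lemma}\label{l:glue}
Suppose $W$ has type FC. Let $I=I_1\cup I_2$ and $K=I_1\cap I_2$, where each spherical subset of $I$ lies in $I_1$ or in $I_2$. Let $V$ be a finite coloured chamber system over $K$. For $i=1,2$ let $Y_i$ be a finite chamber system over $I_i$, and $p_i\colon Y_i\to V$ a covering over $K$. Assume that:
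\begin{enumerate}
\item $\kappa_s\circ p_i$ is constant on $t$--panels, for all $s\in K$ and $t\in I_i\cap\lk(s)$; and
\item $|p_1^{-1}(x)|=|p_2^{-1}(x)|$ for all $x\in V$.
\end{enumerate}
Then there is a finite chamber system $Y$ over $I$, with surjections $r_i\colon Y\to Y_i$ which are coverings over $I_i$, have fibres of constant size, and satisfy $p_1r_1=p_2r_2$.
\end{lemma}

\begin{proof}
Write $\kappa_s$ for $\kappa_s\circ p_i$. Let $E$ be the set of cells of $Y_1\sqcup Y_2$ of type contained in $K$, each taken together with its type. Let $Q=\Sym(E)$, acting on the right. For $s\in K$ and a colour $\kappa$, say that a cell $R\in E$ of type $T$ \emph{meets} $(s,\kappa)$ if $T\cup\{s\}$ is spherical and $\kappa_s(c)=\kappa$ for some $c\in R$. Let $\sigma_{s,\kappa}$ send such a cell to the cell containing $c$ whose type is the symmetric difference of $T$ and $\{s\}$, and fix all other cells. By (C2) this is well defined, and its square is the identity.

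We claim that $\sigma_{s,\kappa}$ and $\sigma_{t,\kappa'}$ commute if $s$ and $t$ are adjacent and $(\kappa,\kappa')$ is a value of $(\kappa_s,\kappa_t)$ on $V$. Suppose $R$ meets both $(s,\kappa)$ and $(t,\kappa')$. Then $T\cup\{s,t\}$ is spherical, since $W$ has type FC. Moreover a single $c\in R$ has both colours, by (C3) if $s,t\in T$ and by (C1) otherwise. Consider the four cells containing $c$ whose types differ from $T$ by a subset of $\{s,t\}$. They all meet both pairs, and the two permutations preserve this set of four cells and commute on it. Consequently a cell meeting only $(s,\kappa)$ is sent by $\sigma_{s,\kappa}$ to another such cell, and $\sigma_{t,\kappa'}$ fixes both. The same holds with the roles exchanged, which proves the claim.

For a chamber $c$ of $Y_i$ or $V$, put $\sigma_s(c)=\sigma_{s,\kappa_s(c)}$ if $s\in K$, and $\sigma_s(c)=1$ otherwise. Make $Y_i\times Q$ and $V\times Q$ chamber systems by declaring that
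\[
(c,x)\sim_s(d,y)\quad\text{when}\quad c\sim_s d \ \text{ and }\ x\sigma_s(c)=y\sigma_s(d).
\]
For $T\subset I_i$ spherical, the factors of $\sigma_T(c)=\prod_{t\in T}\sigma_t(c)$ commute, by the claim. By (1), moving within an $s$--panel, for $s\in T$, changes only the factor $\sigma_s$. Hence the cells of $Y_i\times Q$ over a cell $R$ of type $T$ are the level sets of $x\sigma_T(c)$ on $R\times Q$. So $Y_i\times Q\to Y_i$ is a covering over $I_i$.

Now regard a chamber $c$ of $Y_i$ as an element of $E$. For $s\in K$, the cell $c\,\sigma_s(c)$ is the $s$--panel of $c$. Therefore $(c,x)\sim_s(d,y)$ implies that
\[
c\,x^{-1}=c\,\sigma_s(c)\,(x\sigma_s(c))^{-1}=d\,\sigma_s(d)\,(y\sigma_s(d))^{-1}=d\,y^{-1}.
\]
Thus on each $K$--residue of $Y_i\times Q$, the second coordinate determines the first. The map $p_i\times\mathrm{id}$ is then injective on each $K$--residue. It is bijective on $s$--panels for $s\in K$, so it takes each $K$--residue isomorphically onto a $K$--residue of $V\times Q$. By (2), each $K$--residue of $V\times Q$ has equally many such preimages for $i=1$ and $i=2$. Hence there is an isomorphism $Y_1\times Q\to Y_2\times Q$ of chamber systems over $K$, commuting with the maps to $V\times Q$. Identifying the two sets by this isomorphism gives $Y$.
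\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:fuchsian}(1)]
Number the sides cyclically, so that $S=\{1,\ldots,k\}$. If $k=4$, some angle is less than $\pi/2$, and for use in Section~\ref{s:commensurability} we arrange that $m_{34}\geq 3$. Put
\[
K=\{1,3\},\qquad I_1=\{1,2,3\},\qquad I_2=\{3,4,\ldots,k,1\}.
\]
Then $I_1$ and $I_2$ are paths with ends $K$. We first construct measured $A$--systems $\Omega_i$ over $I_i$ such that:
\begin{enumerate}
\item[(a)] each $K$--residue is the product $\PP\times\PP$, with $\lambda_1$ and $\lambda_3$ the two coordinates; and
\item[(b)] if $j\in I_i$ is adjacent to an element of $K$, each $j$--panel meets each $K$--residue at most once.
\end{enumerate}

For a path $I$ with three vertices, the group $W^\circ_I$ is a quotient of $(\Z_2\times\Z_2)*\Z_2$. The latter has growth series $(1+t)^2/(1-t-t^2)$, which converges at $t=1/2$. So for every $q$, Lemma~\ref{l:birkhoff} applies to the restriction of $A^\circ$ to $I$. The result is a measured $A$--system over $I$ whose components are buildings, and in which the two ends of $I$ have residues $\PP\times\PP$. This gives $\Omega_1$, and also $\Omega_2$ if $k=4$.

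For $k\geq 5$ we use fibre products. Suppose $\Omega'$ and $\Omega''$ are measured labelled systems over $I'$ and $I''$, and that for $J=I'\cap I''$ all their $J$--residues are the labelled system $\PP^J$. Then $\Omega'=\PP^J\times Z'$ and $\Omega''=\PP^J\times Z''$, where $Z'$ and $Z''$ are the spaces of $J$--residues. The product $\PP^J\times Z'\times Z''$ is a measured labelled system over $I'\cup I''$. Over $I'$ it is a union of copies of $\Omega'$, and over $I''$ a union of copies of $\Omega''$.

Taking fibre products of the $\Delta_{\{j,j+1\}}$ over panels gives a finite $A$--system $Y''$ over $\{3,\ldots,k-1\}$. Let $\Omega''=\PP\times Y''$, with the copies of $\PP$ as $1$--panels. Let $\Omega'$ be the system over $\{k-1,k,1\}$ found above, and let $\Omega_2$ be the fibre product over $J=\{1,k-1\}$. Property (a), and property (b) for $j=4$, hold because they hold in $\Omega''$. The chambers of a $k$--panel have distinct $Z'$--coordinates, and this coordinate is constant on $K$--residues. So (b) holds for $j=k$ too.

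Next we colour. For $s\in K$ let $j$ be the neighbour of $s$ in $I_i$. Join two $j$--panels of $\Omega_i$ if they meet a common $K$--residue, and choose a proper Borel colouring of this graph with $N$ colours, using the same $N$ for all $i$ and $s$. Let $\kappa_s(c)$ be the colour of the $j$--panel of $c$. By (b), $\kappa_s$ is injective on $K$--residues. Replace $\Omega_i$ by $\Omega_i\times\Sym(N)\times\Sym(N)$, using the two new coordinates to permute the values of $\kappa_1$ and of $\kappa_3$.

Let $V$ be the disjoint union of copies of $\PP\times\PP$, one for each pair of injections $\kappa_1,\kappa_3\colon\PP\times\PP\to\{1,\ldots,N\}$. There are natural maps $p_i\colon\Omega_i\to V$, which are coverings over $K$. Because of the random permutations, both are uniformly distributed on $V$.

Apply Lemma~\ref{l:path} to $\Omega_i$, decorated by $p_i$ and the labels. We obtain finite $A$--systems $Y_i$ over $I_i$, with coverings $p_i\colon Y_i\to V$ over $K$ whose fibres have constant size. After taking disjoint copies, the two sizes agree. Lemma~\ref{l:glue} now gives a finite chamber system over $S$. The labels $\lambda_1$ and $\lambda_3$ factor through $V$, so the labellings pulled back from $Y_1$ and $Y_2$ agree and make it an $A$--system. Let $Y$ be one of its components, and apply Proposition~\ref{p:lattice}.
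\end{proof}

For later use, we note that $Y=\G\bs X$ carries functions $\kappa_1$ and $\kappa_3$ such that
\begin{equation}\label{e:colours}
\text{$\kappa_s$ is injective on $s$--panels, and constant on $t$--panels for $t\in\lk(s)$.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:general}]
Let $\Omega$ be the system given by Lemma~\ref{l:birkhoff} for $A^\circ$. The words spherical, cell and adjacent continue to refer to $W$. Since $A$ and $A^\circ$ agree on spherical sets, $\Omega$ is a measured $A$--system. Its $\lk(s)$--residues are finite, by hypothesis.

We first colour $\Omega$. Call a $\lk(s)$--residue, together with the letter $s$, a \emph{sheet}, and let $H_s(c)$ be the one containing $c$. Join two sheets if they meet a common cell. This is a Borel graph of bounded degree, so there is a finite Borel colouring $\chi$ which distinguishes sheets at distance $1$ or $2$. Put
\[
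\kappa_s(c)=\bigl(\chi(H_s(c)),\ \{\chi(H): H \text{ is a sheet meeting } H_s(c)\}\bigr).
\]
Then (C1) is clear. In (C2), the two chambers lie in the same sheet, and a $\lk(s)$--residue meets a cell of type $T$ in a cell of type $T-\{s\}$. In (C3), the hypothesis implies that $H_s(c)$ meets a sheet $H$ with $\chi(H)=\chi(H_t(d))$. Both $H$ and $H_t(d)$ are joined to $H_s(c)$, so $H=H_t(d)$. Thus $H_s(c)$, $H_t(d)$ and $R$ meet pairwise. They have a common chamber, as the components of $\Omega$ are buildings, and this chamber has the required colours.

Let $f\colon\Omega\to D$ be a decoration. A \emph{model} of $f$ over $I$ is a finite decorated chamber system over $I$, each of whose cells is isomorphic to a decorated cell of $\Omega$. Its \emph{census} is the vector in $\Z^D$ counting the chambers with each decoration. We prove, by induction on $|I|$, that for every $f$ the distribution of $f$ is a nonnegative linear combination of censuses of models over $I$.

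If $I$ is spherical, the decorated $I$--residues of $\Omega$ are themselves models, and the statement follows. Otherwise there are $u,v\in I$ with $m_{uv}=\infty$. Put
\[
I_1=I-\{u\},\qquad K=I\cap\lk(u),\qquad I_2=K\cup\{u\}.
\]
Both $I_i$ are smaller than $I$, and each spherical subset of $I$ lies in one of them. The $K$--residues of $\Omega$ are finite of bounded size. Decorated by $f$ and the $\kappa_s$, they fall into finitely many isomorphism classes. Let $V$ be the disjoint union of representatives, which is a coloured system over $K$. Choose a Borel map $p\colon\Omega\to V$ which is a decorated isomorphism on each $K$--residue.

By induction, for $i=1,2$ the distribution of $p$ lies in a cone spanned by finitely many censuses of models of $p$ over $I_i$. The intersection of these two cones is a rational polyhedral cone. It is therefore spanned by finitely many vectors, each of which is the census both of a model $Y_1$ over $I_1$ and of a model $Y_2$ over $I_2$. Such a pair satisfies the hypotheses of Lemma~\ref{l:glue}, since its cells are copies of cells of $\Omega$. That lemma gives a model of $p$ over $I$ with proportional census. As $f$ factors through $p$, the induction is complete.

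Taking $I=S$ and $f=(\lambda_s)_{s\in S}$ gives a nonempty finite $A$--system, and we apply Proposition~\ref{p:lattice} to a component.

Finally, if the nerve has no triangles then $W$ has type FC, and each $\lk(s)$ generates a finite abelian subgroup of $W^\circ$. The series converges for $q\geq|S|$, because $W^\circ$ has at most $|S|(|S|-1)^{n-1}$ elements of length $n\geq1$.
\end{proof}

\section{Commensurability of lattices}\label{s:commensurability}

Let $X$ be Fuchsian with $k\geq 4$, and keep the notation $K$, $I_1$, $I_2$ and $Y=\G\bs X$ from the proof of Theorem~\ref{t:fuchsian}(1).

A \emph{projective structure} on a panel is a $\PGL_2(q)$--orbit of bijections from the panel to $\PP$. The labels give a projective structure on each panel of $\Delta_T$. An \emph{atlas} on $X$ is a choice of projective structure on every panel, such that each cell of rank $2$ is isomorphic to the corresponding $\Delta_T$, with these structures. A map which preserves projective structures is called \emph{projective}. The labelling of $Y$ lifts to a $\G$--invariant atlas on $X$.

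Let $T=\{s,t\}$ be spherical, and let $\cG_T$ be the group of $\F_q$--points of the adjoint group of type $T$. It acts projectively and chamber-transitively on $\Delta_T$. The simple roots form a basis for the characters of the adjoint torus, so the stabiliser of a chamber maps onto the product of the two affine groups acting on its panels. Hence:
\begin{enumerate}
\item[(E)] Let $c$ and $c'$ be chambers in cells $R$ and $R'$ of type $\{s,t\}$, with atlases. Any projective bijections from the $s$-- and $t$--panels of $c$ to those of $c'$, both taking $c$ to $c'$, extend to a projective isomorphism $R\to R'$.
\end{enumerate}
If $m_{st}\geq3$, every type-preserving automorphism of $\Delta_T$ is the product of an element of $\cG_T$ and a field automorphism (Tits, Chapter~5 of~\cite{ti1}). A nontrivial field automorphism is not projective on any panel. So in this case the restriction of an atlas to a cell of type $T$ is determined by the structure on any one of its panels.

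\begin{lemma}\label{l:atlas}
Every uniform lattice in $\Aut(X)$ has a finite index subgroup which preserves types, acts freely on cells, and preserves some atlas.
\end{lemma}

\begin{proof}
Dividing each chamber into $k$ squares makes $X$ a CAT(0) square complex, and the lattice is word-hyperbolic. By Agol~\cite{a} and Haglund--Wise~\cite{hw}, it is virtually torsion-free and its quasiconvex subgroups are separable. We may thus assume that it preserves types and acts freely on cells.

Let $J$ be a component of the graph on $S$ whose edges are the pairs with $3\leq m_{st}<\infty$. Let $J^+$ consist of $J$ and its neighbours in the nerve. For a $J^+$--residue $R$, let $\cS(R)$ be the set of families of projective structures on the panels of $R$ with type in $J$, subject to two conditions on each cell of type $\{s,t\}$ with $s\in J$. If $m_{st}\geq3$, the cell is projectively isomorphic to $\Delta_{\{s,t\}}$. If $m_{st}=2$, the natural bijections between its $s$--panels are projective. An atlas is exactly a choice of one element of $\cS(R)$ for each $J$ and $R$. In particular $\cS(R)$ is nonempty.

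An element of $\cS(R)$ is determined by the structure on one panel. Indeed, the structure on one panel through a chamber $c$ determines it on all panels through $c$ with type in $J$, since $J$ is connected. A chamber adjacent to $c$ in $R$ either shares one of these panels, or has a panel in natural bijection with one of them. So $\cS(R)$ is finite.

The stabiliser of $R$ in the lattice acts cocompactly on $R$, so is quasiconvex. The same is then true of the kernel of its action on $\cS(R)$. There are finitely many orbits of residues $R$. By separability, the lattice has a finite index normal subgroup in which the stabiliser of each $R$ acts trivially on $\cS(R)$. We may then choose elements of the sets $\cS(R)$ equivariantly for this subgroup.
\end{proof}

Write $K(c)$ for the $K$--residue of a chamber $c$, and $B_r(c)$ for the set of chambers of $K(c)$ at gallery distance at most $r$ from $c$.

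\begin{lemma}\label{l:extend}
Let $I$ be $I_1$ or $I_2$.
\begin{enumerate}
\item Given two atlases on $X$, every isomorphism between $K$--residues which takes the first atlas to the second extends to such an isomorphism between $I$--residues.
\item Let $I=I_2$, fix an atlas, and let $c$ lie in a panel $\pi$ with type in $I-K$. Every projective automorphism of $K(c)$ which fixes $B_2(c)$ pointwise extends to a projective automorphism of the $I$--residue, which fixes $K(d)$ pointwise for all $d\in\pi-\{c\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In an $I$--residue, consider the cells of rank $2$ and the panels with type in $I-K$, joined by inclusion. Since $I$ is a path and the residue is simply connected, this graph is a tree $\cT$. The vertices containing a given chamber form a segment. So an isomorphism of $I$--residues may be defined one cell at a time, provided that the definitions agree on the panels in $\cT$.

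The vertices of $\cT$ which meet $K(c)$ form a subtree $\cT_c$. A cell of type $T$ in $\cT_c$ meets $K(c)$ in a single panel if $T$ contains an end of $I$, and in a single chamber otherwise. We call these \emph{end cells} and \emph{middle cells}, respectively.

For (1), let $\alpha$ be the given map on $K(c)$. Start with any projective map agreeing with $\alpha$ at $c$, on a panel of $\cT$ containing $c$, and work outwards. Suppose that we enter a new cell $C$ through a panel $\rho$. If $C$ is in $\cT_c$ then so is $\rho$, and the map on $\rho$ agrees with $\alpha$ at the chamber $\rho\cap K(c)$. By (E), the two maps extend to $C$ together. If $C$ is not in $\cT_c$, take any projective extension of the map on $\rho$.

For (2), start instead with the identity on the subtree $\bigcup_{d\in\pi-\{c\}}\cT_d$, and work outwards in the same way. It suffices to check that every cell in $\cT_c\cap\cT_d$ meets $K(c)$ inside $B_2(c)$. Note that $K(c)$ and $K(d)$ are disjoint. Suppose a segment in $\cT_c\cap\cT_d$ passes through a cell $C$, entering and leaving by panels $\rho\neq\rho'$. If $C$ were a middle cell, then $\rho$ and $\rho'$ would share the two chambers $C\cap K(c)$ and $C\cap K(d)$, which is impossible. So $C$ is an end cell. The four panels $\rho$, $\rho'$, $C\cap K(c)$ and $C\cap K(d)$ form a circuit, so $C$ is a generalised $2$--gon.

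Two end cells are consecutive in $\cT$ only if $k=4$, and then one of them is not a generalised $2$--gon, as $m_{34}\geq3$. Hence a segment from $\pi$ in $\cT_c\cap\cT_d$ contains at most two cells. The first meets $K(c)$ inside $B_1(c)$, and the second inside $B_2(c)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:fuchsian}(2)]
Let $\G'$ be a uniform lattice as provided by Lemma~\ref{l:atlas}, and put $Y'=\G'\bs X$. It suffices to find a nonempty finite chamber system which covers both $Y$ and $Y'$. We build such systems over $I_1$ and over $I_2$, and then glue them. Below, an \emph{isomorphism} of residues means one which takes the $\G$--invariant atlas to the $\G'$--invariant atlas.

\smallskip
\noindent\emph{Step 1: random isomorphisms.}
Since $K$--residues are trees of panels, there is an isomorphism $K(c)\to K(c')$ taking any given chamber $c$ to any given chamber $c'$. By Lemma~\ref{l:extend}(1), the same is true for $I_i$--residues. The set of such isomorphisms is acted on simply transitively by a profinite group, so has a Haar probability measure.

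Let $\Omega_i$ be the set of pairs $(c,\phi)$, where $\phi$ is an isomorphism defined on the $I_i$--residue of $c$, taken modulo $\G\times\G'$. Put $(c,\phi)\sim_s(d,\phi)$ when $c\sim_s d$. The maps $(c,\phi)\mapsto\G c$ and $(c,\phi)\mapsto\G'\phi(c)$ are coverings of $Y$ and $Y'$ over $I_i$. Give $\Omega_i$ the measure which is uniform on $Y\times Y'$ and is Haar measure on each fibre.

Let $\pi$ and $\pi'$ be $s$--panels of $X$. The stabiliser of $\pi$ in the projective automorphism group of its $I_i$--residue is transitive on $\pi$. So the part of $\Omega_i$ lying over $\pi$ and $\pi'$ is the product of $\pi$, with uniform measure, and the set of $\phi$ with $\phi(\pi)=\pi'$, with Haar measure. Thus $\Omega_i$ is a measured system.

Let $g_r(c,\phi)$ be the class of the pair $(c,\phi|_{B_r(c)})$ modulo $\G\times\G'$. This decoration determines the images in $Y$ and $Y'$, so it is injective on panels. By Lemma~\ref{l:extend}(1), the restriction of $\phi$ to $K(c)$ is Haar distributed. Hence $g_r$ has the same distribution on $\Omega_1$ and $\Omega_2$, and each of its values has positive rational probability.

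\smallskip
\noindent\emph{Step 2: a common cover over $I_1$.}
Apply Lemma~\ref{l:path} to $\Omega_1$ and $g_3$. We obtain a finite system $Z_1$ which covers $Y$ and $Y'$ over $I_1$, and on which $g_3$ has the distribution just described. Let $V$ be $Z_1$ regarded as a chamber system over $K$.

Put $g=g_2$. For $s\in K$, let $h_s$ assign to a chamber the set of values of $g$ on its $s$--panel. Then $(g,h_s)$ is a function of $g_3$, given by the same rule on $\Omega_1$, on $\Omega_2$ and on $V$. Therefore
\begin{equation}\label{e:same}
\text{$(g,h_s)$ has the same distribution on $V$ as on $\Omega_2$.}
\end{equation}

\smallskip
\noindent\emph{Step 3: a matching common cover over $I_2$.}
For each edge $T$ of the path $I_2$, and each cell $R$ of type $T$ in $\Omega_2$, choose a random map $\psi\colon R\to V$ preserving $g$, as follows. If $T\cap K=\emptyset$, send the chambers $\omega\in R$ independently to uniformly chosen chambers of $V$ with the same value of $g$. If $T\cap K=\{s\}$, send the $s$--panels of $R$ independently onto uniformly chosen $s$--panels of $V$ with the same set of values of $g$. These exist by~\eqref{e:same}. The pairs $(\omega,\psi)$ form a measured system over $T$, which we decorate by $\psi(\omega)$.

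Let $j\in T-K$, and consider a random $j$--panel of this system. We claim that, given the values of $g$ on the panel, the chambers $\psi(\omega)$ are independent, and each is uniformly distributed in the appropriate fibre of $g\colon V\to g(V)$. If $T\cap K=\emptyset$ this is the definition.

Suppose $T\cap K=\{s\}$. Distinct chambers $\omega$ of the $j$--panel lie in distinct $s$--panels. So, given the cell, the $\psi(\omega)$ are independent, and $\psi(\omega)$ is uniform among the chambers of $V$ with the same value of $(g,h_s)$ as $\omega$. By~\eqref{e:same}, it remains to show that, given the values of $g$ on the panel, the $h_s(\omega)$ are independent, and the law of $h_s(\omega)$ depends only on $g(\omega)$.

Lift the images of the panel in $Y$ and $Y'$ to panels $\pi$ and $\pi'$ of $X$. Knowing the values of $g$ is the same as knowing $\phi$ on $\bigcup_{c\in\pi}B_2(c)$. So $\phi$ is then Haar distributed on a coset $\phi_0N$, where $N$ is the group of projective automorphisms of the $I_2$--residue fixing this union pointwise. Let $N_c$ be the group of projective automorphisms of $K(c)$ fixing $B_2(c)$ pointwise. By Lemma~\ref{l:extend}(2), restriction maps $N$ onto $\prod_{c\in\pi}N_c$. Hence the maps $\phi|_{K(c)}$ are independent, and each is Haar distributed among the isomorphisms which extend $\phi_0|_{B_2(c)}$. This proves the claim.

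By the claim, the systems for consecutive edges $T$ give the same distribution on decorated $j$--panels. Also $\psi(\omega)$ is uniformly distributed on $V$, by the claim and~\eqref{e:same}. Lemma~\ref{l:path} now gives a finite system $Z_2$ over $I_2$, and a map $Z_2\to V$ with fibres of constant size $n\geq1$. By construction this map is a covering over $K$. As $\psi$ preserves $g$, its compositions with the maps from $V$ to $Y$ and $Y'$ are coverings over $I_2$.

\smallskip
\noindent\emph{Step 4: gluing.}
Colour $V$ by pulling back $\kappa_1$ and $\kappa_3$ from $Y$. By~\eqref{e:colours}, Lemma~\ref{l:glue} applies to $Z_2$ and the disjoint union of $n$ copies of $Z_1$. The result is a finite chamber system $Z$ over $S$ with a map to $V$. The resulting maps from $Z$ to $Y$ and $Y'$ are coverings over both $I_1$ and $I_2$, hence over $S$. The universal cover of a component of $Z$ is thus identified with $X$ in two ways. The automorphism of $X$ relating them conjugates a finite index subgroup of $\G'$ to a finite index subgroup of $\G$.
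\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:fuchsian}(3)]
Xie~\cite{x} proved that a quasi-isometry between Fuchsian buildings which admit uniform lattices lies at finite distance from an isomorphism. By (1), this applies to $X$. It follows in the usual way that a finitely generated group $H$ quasi-isometric to $X$ acts on $X$ properly and cocompactly. By Agol's theorem~\cite{a}, $H$ has a torsion-free subgroup of finite index. This subgroup acts faithfully, so is a uniform lattice in $\Aut(X)$, and we apply (2).
\end{proof}

\end{document}
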